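\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{Id}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Topological centralizers of $C^1$-generic conservative diffeomorphisms}
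\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a $C^1$-generic volume-preserving or symplectic diffeomorphism either is Anosov or commutes with no homeomorphism other than its own powers. The Anosov exception cannot be removed, but in that case every additional symmetry is singular with respect to the volume. When there is no dominated splitting, we also show that every continuous surjection commuting with the generic diffeomorphism is one of its powers.

\medskip
\noindent{\bf Key words:} topological centralizer, conservative dynamics, periodic points, $C^1$-generic properties.
\end{abstract}

\section*{Introduction}

Let $M$ be a closed connected manifold of dimension $d\ge2$. For $f\in\Diff^1(M)$, write $Z^1(f)$ for the group of $C^1$ diffeomorphisms that commute with $f$, and $Z^0(f)$ for the group of homeomorphisms that commute with $f$. Either group is called \emph{trivial} when it equals $\langle f\rangle$. Smale \cite{Sm} asked whether most diffeomorphisms have trivial smooth centralizer. The larger group $Z^0(f)$ is an invariant of topological conjugacy, and the same question can be asked of it.

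\begin{question}\label{q.main}
For which $C^1$-generic diffeomorphisms is $Z^0(f)$ trivial?
\end{question}

The earlier results closest to ours are the following.
\begin{itemize}
\item Smale's question was answered on the circle by Kopell \cite{Ko}, and for classes of Axiom A systems by Togawa \cite{To} and by Palis and Yoccoz \cite{PY}.
\item Bonatti, Crovisier and Wilkinson proved that $Z^1(f)$ is trivial for $C^1$-generic volume-preserving and symplectic diffeomorphisms \cite{BCW1,BCW2}, and then for $C^1$-generic diffeomorphisms \cite{BCW3}. Their method controls the distortion of derivatives and extends to bi-Lipschitz homeomorphisms. ``Generic'' cannot be replaced by ``open and dense'' \cite{BCVW}.
\item For expansive $f$, the group $Z^0(f)$ is discrete \cite{Wa}. Rocha and Varandas \cite{RV} studied centralizers on hyperbolic basic sets. Petkovi\'c \cite{Pe} computed $Z^0(f)$ for non-accessible perturbations of certain toral automorphisms.
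\end{itemize}

We prove two results. Theorem~\ref{t.A} removes the regularity assumption on the commuting map from the main theorem of \cite{BCW1}, apart from one necessary exception. Theorem~\ref{t.B} also removes invertibility when there is no dominated splitting.

\subsection*{A) Homeomorphisms commuting with a generic conservative diffeomorphism}

Throughout, $\cG$ is one of two Baire spaces: the space $\Diff^1_\mu(M)$ of $C^1$ diffeomorphisms preserving a smooth volume form $\mu$, or the space $\Symp^1(M)$ of $C^1$ diffeomorphisms preserving a smooth symplectic form $\omega$. In the second case we set $\mu=\omega^{d/2}$.

\begin{theorem}\label{t.A}
There is a residual set $\cR\subset\cG$ with the following property. Let $f\in\cR$, and let $g$ be a homeomorphism of $M$ such that $gf^ag^{-1}=f^b$ for some non-zero integers $a,b$.
\begin{enumerate}
\item[(a)] If $f$ is not Anosov, then $g$ is a power of $f$.
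\item[(b)] If $f$ is Anosov, then either $g$ is a power of $f$, or $g_*\mu$ is singular with respect to $\mu$.
\end{enumerate}
\end{theorem}

Diffeomorphisms and bi-Lipschitz homeomorphisms preserve the measure class of $\mu$. The case $a=b=1$ therefore contains the theorem of \cite{BCW1,BCW2}. If $M$ carries no Anosov diffeomorphism, for instance if $M$ is a sphere or a surface of genus at least two, then $Z^0(f)$ is trivial for generic $f\in\cG$.

The exception in (b) does occur. A hyperbolic automorphism of $\TT^d$ commutes with $-\id$. By structural stability, every nearby diffeomorphism commutes with a non-trivial involution, and this involution is not one of its powers.

By (a), a generic non-Anosov $f$ is not topologically conjugate to its inverse. Even its partition into orbits has no further symmetry:

\begin{corollary}\label{c.orbit}
Let $f\in\cR$ be non-Anosov. A homeomorphism that maps each orbit of $f$ onto an orbit of $f$ is a power of $f$.
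\end{corollary}

\subsection*{B) Non-invertible symmetries}

\begin{theorem}\label{t.B}
For generic $f\in\cG$ with no dominated splitting on $M$, every continuous surjection $g\colon M\to M$ with $gf=fg$ is a power of $f$.
\end{theorem}

This covers all generic non-Anosov area-preserving diffeomorphisms of surfaces, and generic volume-preserving diffeomorphisms of even-dimensional spheres. Some hypothesis such as surjectivity is needed, because a constant map onto a fixed point commutes with $f$. We have not been able to extend Theorem~\ref{t.B} to non-Anosov diffeomorphisms with a dominated splitting.

\subsection*{Structure of the paper}

Section~\ref{s.marked} gives a criterion for a commuting map to be a power of $f$, and reduces Theorem~\ref{t.A}(a) to a perturbation result. That result is proved in Section~\ref{s.pert}. Section~\ref{s.anosov} treats the Anosov case, and Section~\ref{s.surj} proves Theorem~\ref{t.B}. The elementary conservative perturbations used throughout are collected in Appendix~\ref{s.app}.

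\section{Marked orbits}\label{s.marked}

A homeomorphism commuting with $f$ need not respect any derivative, but it permutes the finite set $\Fix(f^n)$. Suppose that more than half of this set lies in a thin tube around one periodic orbit. Then some point of the tube is sent into the tube, so along that orbit the homeomorphism is close to a power $f^j$. Suppose also that the orbit is almost dense and has one distinctly longest visit to a fixed saddle. That visit acts as a marker, and it bounds $j$.

Markers are classical in symbolic dynamics. Boyle and Krieger \cite{BK} showed that an automorphism of an irreducible shift of finite type that preserves all periodic orbits is a power of the shift; see \cite{RV} for basic sets. The creation of arbitrarily many periodic points from a non-hyperbolic one was used in \cite{Ka,BDF} to obtain fast growth of the number of periodic points. We combine these two ideas.

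\subsection{A criterion for being a power}

An open set $U$ \emph{isolates} an invariant set $O$ if $O\subset U$ and $O=\bigcap_{n\in\ZZ}f^n(\overline U)$.

Let $U\subset V$ be open sets, and let $\xi=(x_i)_{i\in\ZZ}$ be a $q$-periodic sequence in $M$ that is not contained in $V$. A \emph{stay} is a maximal interval of integers $I$ such that $x_i\in V$ for all $i\in I$. We write $|I|$ for its cardinality.

\begin{definition}
The sequence $\xi$ is \emph{$(U,V,k)$-marked} if it is $1/k$-dense in $M$ and has two stays $I_1,I_2\subset[0,q)$, with midpoints $c_1,c_2$, such that:
\begin{enumerate}
\item[(M1)] $x_i\in U$ for $i\in I_1\cup I_2$;
\item[(M2)] $|I_1|\ge|I_2|+k\ge2k$, and every stay that is not a translate of $I_1$ or $I_2$ by $q\ZZ$ has cardinality at most $|I_2|-k$;
\item[(M3)] $k\le2|c_1-c_2|\le q-k$.
\end{enumerate}
A point $y$ \emph{$k$-follows} $\xi$ under $f$, with phase $j$, if
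$$\dist(f^i(y),x_{i+j})<1/k\quad\text{for all }|i|\le2q.$$
\end{definition}

For fixed $\xi$ and $k$, following is an open condition on $(f,y)$. Both notions become stronger as $k$ increases. The second stay and (M3) serve only to exclude time reversal.

\begin{proposition}\label{p.crit}
Let $a\ge1$ and $\eps\in\{1,-1\}$. Let $f$ be a homeomorphism of $M$ with $f^a$ transitive, and let $g\colon M\to M$ be a continuous map with $gf^a=f^{\eps a}g$. Let $O$ be a periodic orbit isolated by $U$, and let $V\supset U$ be an open set containing the $f$-orbits of all points of $g(O)$.

Assume that for every $k$ there are a $(U,V,k)$-marked sequence $\xi$ and a point $y$ such that both $y$ and $g(y)$ $k$-follow $\xi$. Then $\eps=1$ and $g$ is a power of $f$.
\end{proposition}

\begin{proof}
The union $\Sigma$ of the orbits of the points of $g(O)$ is finite. Choose $\rho>0$ such that $V$ contains the $2\rho$-neighborhood of $\Sigma$. Choose a neighborhood $W$ of $O$ such that $f^l(g(w))$ is within $\rho$ of $\Sigma$ whenever $w\in W$ and $|l|\le a$. Since $U$ isolates $O$, compactness gives an integer $N$ such that
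\begin{equation}\label{e.iso}
\dist(f^l(w),U)\le1/N\ \text{ for all }|l|\le N\quad\Longrightarrow\quad w\in W.
\end{equation}
Take $k>4N+a+1/\rho$. Let $j_0\in[0,q)$ and $j_1$ be phases for $y$ and $g(y)$, and put
$$\tau(t)=j_1+\eps(t-j_0).$$
For $\nu=1,2$, let $I_\nu^\circ$ be $I_\nu$ with its first $N$ and last $N$ elements removed.

\medskip
\noindent\emph{Claim. Each interval $\tau(I^\circ_\nu)$ is contained in a stay.}

Let $t\in I_\nu^\circ$ be such that $i=t-j_0$ is a multiple of $a$. By (M1) and \eqref{e.iso}, $f^i(y)\in W$. Hence, for $|l|\le a$, the point $f^{\eps i+l}(g(y))=f^l(g(f^iy))$ is within $\rho$ of $\Sigma$. Since $g(y)$ follows $\xi$, we get $x_{\tau(t)+l}\in V$. Every element of $I^\circ_\nu$ is within $a$ of such a $t$, and the claim follows.

\medskip
By (M2), $\tau(I_1^\circ)$ is too long to lie in any stay other than a translate of $I_1$. Modulo $q$, it therefore covers all but $2N$ elements of $I_1$. The interval $\tau(I_2^\circ)$ is disjoint from it modulo $q$, and has more than $\max(2N,|I_2|-k)$ elements. So it lies in a translate of $I_2$. Comparing midpoints gives
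$$\dist\bigl(\tau(c_\nu)-c_\nu,\,q\ZZ\bigr)\le N,\qquad\nu=1,2.$$
If $\eps=-1$, subtraction shows that $2(c_1-c_2)$ is within $2N$ of $q\ZZ$, contrary to (M3). Thus $\eps=1$, and $j_1-j_0\equiv j \pmod q$ for some $|j|\le N$.

Let $z=f^i(y)$ with $i\in a\ZZ\cap[0,q]$. Both $g(z)=f^i(g(y))$ and $f^j(z)$ are within $1/k$ of $x_{i+j_1}$, so
$$\dist(g(z),f^j(z))<2/k.$$
These points $z$, together with their first $a-1$ iterates, are $2/k$-dense in $M$.

Now let $k\to\infty$ along a subsequence on which $j$ is constant. The closed set $Z=\{g=f^j\}$ satisfies $Z\cup f(Z)\cup\dots\cup f^{a-1}(Z)=M$, so it has non-empty interior. It is invariant under the transitive map $f^a$. Hence $Z=M$.
\end{proof}

\subsection{Known generic properties}

A \emph{saddle} is a hyperbolic periodic orbit, and its \emph{index} is $\dim E^u$. For a saddle $Q$ of period $\pi$, put
$$\chi(Q)=\frac1\pi\log\bigl|\det Df^\pi|_{E^u}\bigr|.$$
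A fixed point of $f^n$ is \emph{non-degenerate} if $1$ is not an eigenvalue of $Df^n$ at that point.

\begin{theorem}\label{t.known}
Every $f$ in a residual set $\cR_0\subset\cG$ has the following properties.
\begin{enumerate}
\item[(G1)] For each $n\ge1$, all fixed points of $f^n$ are non-degenerate. In particular there are finitely many.
\item[(G2)] The map $f$ is topologically mixing and has a saddle. The transverse homoclinic points of each saddle are dense in $M$. Any two saddles of the same index are homoclinically related.
\item[(G3)] If $f$ is not Anosov, it is a limit of elements of $\cG$ that have a non-hyperbolic periodic point.
\item[(G4)] If $f$ is Anosov, then $f^a$ is ergodic for $\mu$ for all $a\ne0$, and $\chi$ takes different values on different saddles.
\end{enumerate}
\end{theorem}

Property (G1) is due to Robinson \cite{Ro}. In (G2), mixing is proved in \cite{AC} and the density of homoclinic points in \cite{BC,ABC}. The last assertion of (G2) is the usual consequence of this density and the conservative connecting lemma \cite{WX}. Property (G3) is due to Newhouse \cite{Ne} in the symplectic case and to Arbieto and Catalan \cite{ArCa} in the volume-preserving case.

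For (G4), ergodicity is a $G_\delta$ condition, smooth conservative Anosov diffeomorphisms are ergodic \cite{An}, and smooth maps are dense in $\cG$ \cite{Av,Ze}. Lemmas~\ref{l.franks} and \ref{l.linear}(i) allow one to change $\chi$ on one saddle without changing it on another. So each of the countably many equalities between values of $\chi$ defines a nowhere dense set.

\subsection{Crowding and the Baire argument}

\begin{definition}
Let $\xi$ be a periodic sequence and let $k,a\ge1$. We say that $\xi$ is \emph{$(k,a)$-crowded} for $f$ if, for some positive multiple $n$ of $a$, all fixed points of $f^n$ are non-degenerate and more than half of them $k$-follow $\xi$.

We denote by $\cC(U,V,k,a)$ the set of $f\in\cG$ for which some $(U,V,k)$-marked sequence is $(k,a)$-crowded.
\end{definition}

When all fixed points of $f^n$ are non-degenerate, they persist under perturbation and no new ones appear. Hence $\cC(U,V,k,a)$ is open.

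Call a pair of open sets $U\subset V$ \emph{adapted} to a periodic orbit $O$ if $U$ isolates $O$ and
$$\bigl(f(U)\cup f^{-1}(U)\bigr)\cap V\subset U.$$
For an orbit of $f$, a stay in $V$ that enters $U$ then lies entirely in $U$. If $O$ is a saddle contained in a finite invariant set $\Sigma$, and $U,U'$ are small neighborhoods of $O$ and $\Sigma\setminus O$, then $(U,U\cup U')$ is adapted to $O$.

\begin{theorem}[Main perturbation result]\label{t.pert}
There is a residual set $\cR_1\subset\cR_0$ such that every non-Anosov $f\in\cR_1$ has a saddle $O$ with the following property. If $(U,V)$ is adapted to $O$ and $\overline V$ contains only finitely many periodic orbits, then $f$ lies in the closure of $\cC(U,V,k,a)$ for all $k,a\ge1$.
\end{theorem}

Fix a countable basis for the topology of $M$, and let $\cB$ be the family of finite unions of its elements. Let $\cR$ be obtained from $\cR_1$ by removing the boundaries of the open sets $\cC(U,V,k,a)$ with $U,V\in\cB$. These boundaries are nowhere dense, so $\cR$ is residual.

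\begin{proof}[Proof of Theorem~\ref{t.A}(a)]
Let $f\in\cR$ and $gf^ag^{-1}=f^b$. The topological entropy of $f$ is finite, and it is positive by (G2). Hence $|a|=|b|$, and we may assume that $a\ge1$ and $b=\eps a$ with $\eps=\pm1$.

Suppose that $f$ is not Anosov. Let $O$ be the saddle given by Theorem~\ref{t.pert}, and let $\pi$ be its period. Each $p\in O$ is an isolated invariant set of $f^{a\pi}$. Since $g$ conjugates $f^{a\pi}$ to $f^{\pm a\pi}$, so is $g(p)$. Thus the finite union $\Sigma$ of the $f$-orbits through $O\cup g(O)$ is isolated by its small neighborhoods. Choose $U,V\in\cB$ such that $(U,V)$ is adapted to $O$ and $V$ isolates $\Sigma$.

By Theorem~\ref{t.pert} and the definition of $\cR$, we have $f\in\cC(U,V,k,a)$ for every $k$. So there are a $(U,V,k)$-marked sequence $\xi$ and a multiple $n$ of $a$ such that the set $Y$ of fixed points of $f^n$ that $k$-follow $\xi$ contains more than half of $\Fix(f^n)$. As $g$ permutes $\Fix(f^n)$, the sets $Y$ and $g^{-1}(Y)$ intersect. Proposition~\ref{p.crit} shows that $g$ is a power of $f$.
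\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.orbit}]
Let $g$ permute the orbits of $f$, and put $h=gfg^{-1}$. The closed sets $\{h=f^n\}$, $n\in\ZZ$, cover $M$, and two of them can meet only at periodic points. The periodic points are countable by (G1). Since $d\ge2$, any two non-periodic points are joined by an arc that avoids them. By Sierpi\'nski's theorem, an arc has no non-trivial partition into countably many closed sets. Hence $h=f^n$ for a single $n\ne0$, and Theorem~\ref{t.A}(a) applies.
\end{proof}

\section{Proof of Theorem~\ref{t.pert} (Main perturbation result)}\label{s.pert}

We first find saddles with a very weak unstable eigenvalue. Next we build marked saddles that inherit this weakness. A small perturbation then makes such a saddle non-hyperbolic, and a last one makes it crowded.

A linear map is called \emph{conservative} if it preserves the given volume or symplectic form. The notation $\widehat B$ is that of Lemma~\ref{l.linear}. The letter $C$ denotes constants that depend only on $M$, its metric and the preserved form.

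\subsection{Weak saddles}

A saddle of period $\pi$ is \emph{$\delta$-weak} if it has an eigenvalue $\lambda$ with $1<|\lambda|<e^{\delta\pi}$. The set $\cW(u,\delta)$ of $f\in\cG$ that have a $\delta$-weak saddle of index $u$ is open. Let $\cR_1$ be obtained from $\cR_0$ by removing the boundaries of the sets $\cW(u,1/n)$.

\begin{lemma}\label{l.weak}
For every non-Anosov $f\in\cR_1$ there is an integer $u$ such that $f$ has $\delta$-weak saddles of index $u$ for all $\delta>0$.
\end{lemma}

\begin{proof}
Fix $\delta>0$. By (G3), some $f_1$ arbitrarily close to $f$ has a non-hyperbolic periodic point $x$, say of period $q$. By Lemmas~\ref{l.franks} and \ref{l.linear}(ii), we may assume that all eigenvalues of modulus one of $A=Df_1^q(x)$ are roots of unity. Let $m$ be the least common multiple of their orders.

Choose one eigenvector for each of these eigenvalues, up to complex conjugation, taking it real for a real eigenvalue. The sum $v$ of their real parts has minimal period $m$ under $A$. Lemma~\ref{l.create} gives an arbitrarily small perturbation with a point of minimal period $mq$ whose return derivative is as close as we wish to $A^m$.

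The only eigenvalue of modulus one of $A^m$ is $1$. By Lemmas~\ref{l.linear}(iii) and \ref{l.franks}, another arbitrarily small perturbation turns this orbit into a $\delta$-weak saddle.

Thus $f$ lies in the closure of $\bigcup_u\cW(u,\delta)$ for every $\delta$. There are finitely many indices, and $\cW(u,\delta)$ shrinks as $\delta$ decreases. So for some $u$, the map $f$ lies in the closure of every $\cW(u,1/n)$. By the definition of $\cR_1$, it lies in each of these sets.
\end{proof}

\subsection{Marked saddles}

The next construction is the familiar concatenation of periodic orbits inside a homoclinic class; compare \cite{BDP,ABCDW}.

\begin{lemma}\label{l.marked}
Let $f\in\cR_0$, and let $O,Q$ be saddles of the same index. Let $(U,V)$ be adapted to $O$, with $Q\not\subset\overline V$. Given $k\ge1$ and $\theta,\delta>0$, there are an integer $\ell$ and saddles $X=(x_i)$ of arbitrarily large minimal period $q$ such that:
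\begin{enumerate}
\item[(i)] $(x_i)$ is $(U,V,k)$-marked, and $\{x_0,\dots,x_\ell\}$ is already $1/k$-dense;
\item[(ii)] $|\chi(X)-\chi(Q)|<\theta$;
\item[(iii)] if $Q$ is $\delta$-weak, then $\|Df^{-q}|_{E^u(x_0)}\|\ge e^{-2\delta q}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $p\in Q\setminus\overline V$. By (G2), we can choose a transverse heteroclinic orbit from $Q$ to $O$, another from $O$ to $Q$, and finitely many transverse homoclinic points of $Q$ that form a $1/(2k)$-dense set. These orbits, together with $O$ and $Q$, form a compact hyperbolic set $\Lambda$. The maximal invariant set $\Lambda'$ in a small closed neighborhood of $\Lambda$ is hyperbolic, and $E^u$ is continuous on it.

Take $\beta<1/(2k)$ so small that the $\beta$-neighborhood of $O$ lies in $U$ and that of $p$ misses $V$. Below we impose further smallness conditions on $\beta$, which depend only on $\Lambda'$, $Q$, $\theta$ and $\delta$. By the shadowing lemma, there is $\beta'>0$ such that each periodic $\beta'$-pseudo-orbit in $\Lambda$ is $\beta$-shadowed by a periodic orbit in $\Lambda'$.

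Consider the following $\beta'$-pseudo-orbits from $p$ to $p$.
\begin{itemize}
\item The loop $\alpha_0$ is one turn around $Q$.
\item The loop $\alpha_1$ passes through all the chosen homoclinic points.
\item The loop $\gamma(m')$ follows a fixed path from $p$ to $O$, turns $m'$ times around $O$, and follows a fixed path back to $p$.
\end{itemize}
Let $X=(x_i)$ shadow the periodic concatenation
$$\alpha_1\,\gamma(m_1)\,\gamma(m_2)\,\alpha_0^m.$$
Let $q$ be the length of this word, and $\ell$ the length of $\alpha_1\gamma(m_1)\gamma(m_2)$.

The orbit $X$ is outside $V$ at each junction between loops. Hence, if $\pi$ is the period of $O$, there is a constant $c$ independent of $m_1,m_2,m$ with the following property. The loop $\gamma(m_\nu)$ contains a stay $I_\nu$ with
$$m_\nu\pi\le|I_\nu|\le m_\nu\pi+c,$$
and all other stays in $[0,q)$ have cardinality at most $c$. Condition (M1) holds because $(U,V)$ is adapted. Choose $m_2$ and then $m_1$ so large that (M2) holds. This fixes $\ell$, and (M3) then holds for all large $m$. The longest stay is unique modulo $q$, so $q$ is the minimal period. This proves (i).

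Assertion (ii) holds for $\beta$ small and $m$ large, by continuity of the unstable Jacobian on $\Lambda'$.

For (iii) we use the following fact. \emph{If a matrix $A$ has spectral radius greater than $\kappa>0$, then every product of $m$ matrices sufficiently close to $A$ has norm at least $c'\kappa^m$, with $c'>0$ independent of $m$.} To see this, let $E$ be the sum of the generalized eigenspaces of maximal modulus, and $F$ the sum of the others. In adapted norms, the cone $\{|v_F|\le|v_E|\}$ is preserved by all matrices near $A$, and on this cone they multiply $|v_E|$ by at least $\kappa$.

Let $\pi'$ be the period of $Q$. Apply the fact to $A=Df^{-\pi'}|_{E^u(p)}$ and $\kappa=e^{-\delta\pi'}$, in a continuous trivialization of $E^u$ near $p$. For $\beta$ small, it bounds from below the inverse of the unstable derivative along the last $m$ loops. The remaining $\ell$ iterates change the norm by a factor bounded independently of $m$. Thus
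$$\|Df^{-q}|_{E^u(x_0)}\|\ge c''e^{-\delta q}$$
with $c''>0$ independent of $m$, and (iii) follows for large $m$.
\end{proof}

\subsection{Loss of hyperbolicity}

Given a periodic orbit $(x_i)$ of period $q$ and linear maps $L_i$ of $T_{x_i}M$, we call
$$L_0\,Df(x_{q-1})\,L_{q-1}\cdots L_1\,Df(x_0)$$
the \emph{modified return map}.

\begin{lemma}\label{l.nonhyp}
Let $\delta>0$ be small. Let $(x_i)$ be a saddle of period $q\ge\delta^{-1}\log(d/\delta)$ with $\|Df^{-q}|_{E^u(x_0)}\|\ge e^{-2\delta q}$. Then there are conservative maps $L_i$ with $\|L_i-\id\|\le C\delta$ whose modified return map has an eigenvalue of modulus one.
\end{lemma}

\begin{proof}
Put $T=Df^{-q}|_{E^u(x_0)}$, and choose unit vectors $v,w\in E^u(x_0)$ with $\langle w,Tv\rangle=\|T\|$. For $s\in[0,1]$, define a map of $E^u(x_0)$ by
$$R_s=\id\pm s\delta\,\langle w,\cdot\rangle\,v.$$
Since $\tr(TR_1)=\tr T\pm\delta\|T\|$, one choice of sign gives $|\tr(TR_1)|\ge\delta\|T\|$. With this choice, the spectral radius of $TR_1$ is at least $(\delta/d)e^{-2\delta q}\ge e^{-3\delta q}$.

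Let $B_0=e^{-3s\delta}R_s^{-1}$, and for $0<i<q$ let $B_i=e^{-3s\delta}\id$ on $E^u(x_i)$. In the symplectic case the unstable spaces are Lagrangian, so in both cases we may set $L_i=\widehat B_i$.

The modified return map preserves $E^u(x_0)$, and the inverse of its restriction is $e^{3s\delta q}TR_s$. The spectral radius of this inverse is less than $1$ at $s=0$ and at least $1$ at $s=1$. It therefore equals $1$ for some $s$.
\end{proof}

\subsection{Crowding a periodic orbit}

\begin{lemma}\label{l.crowd}
Let $f$ satisfy (G1), and let $\xi=(x_i)$ be a periodic orbit of minimal period $q$. Let $\delta>0$ be small. Suppose that there are conservative maps $L_i$ with $\|L_i-\id\|<\delta$ whose modified return map has an eigenvalue of modulus one.

Then for all $k,a\ge1$ there is $\varphi\in\cG$ with $d_{C^1}(\varphi,\id)\le C\delta$ such that $\xi$ is $(k,a)$-crowded for $\varphi\circ f$.
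\end{lemma}

\begin{proof}
By Lemma~\ref{l.linear}(ii), after changing $L_0$ slightly we may assume that the eigenvalue is a root of unity. The modified return map then has a non-zero periodic vector. Let $m$ be its minimal period, and put $n=amq$.

Write $X=\{x_i\}$ and $P=\Fix(f^n)\setminus X$. The set $P$ is finite. Choose an open neighborhood $D$ of $X$ such that $\overline D$ misses $P$ and consists of points that $k$-follow $\xi$. The latter property persists for all maps $C^0$-close to $f$.

We first control the periodic points outside $D$. Suppose that $f'$ is sufficiently $C^0$-close to $f$ and equals $f$ outside a sufficiently small neighborhood of $X$. By compactness, the fixed points of $f'^n$ in $M\setminus D$ lie near $P$, and there $f'^n=f^n$. Hence
\begin{equation}\label{e.outside}
\Fix(f'^n)\setminus D=P,\quad\text{and these points are non-degenerate.}
\end{equation}

We now make three perturbations, with supports so small that \eqref{e.outside} applies to the result.
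\begin{enumerate}
\item By Lemma~\ref{l.franks}, compose $f$ with a diffeomorphism that fixes each $x_i$ and has derivative $L_i$ there. It is supported in disjoint small balls, so it is $C\delta$-close to the identity in the $C^1$ topology and arbitrarily close in the $C^0$ topology.
\item By Lemma~\ref{l.create}, an arbitrarily $C^1$-small perturbation creates $\#P+1$ points of $D$ that lie on distinct orbits of minimal period $mq$.
\item The conservative matrices $B$ with $\det(B^a-\id)\ne0$ are dense, because $SL(d,\RR)$ and $Sp(d,\RR)$ are connected and this analytic function is not identically zero. By Lemma~\ref{l.franks}, an arbitrarily small perturbation makes the new points non-degenerate for the $n$-th iterate.
\end{enumerate}

Call the result $f'$. For every $f''\in\cG$ sufficiently close to $f'$, the map $f''^n$ has at least $\#P+1$ fixed points in $D$ and exactly $\#P$ outside $D$. Choose such an $f''$ that satisfies (G1). Then $\xi$ is $(k,a)$-crowded for $f''$, and we take $\varphi=f''f^{-1}$.
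\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.pert}]
Let $u$ be given by Lemma~\ref{l.weak}, and let $O$ be any saddle of index $u$. Fix $U,V,k,a$ as in the statement.

For $\delta>0$, take a $\delta$-weak saddle $Q$ of index $u$. If $\delta$ is small, none of the finitely many saddles in $\overline V$ is $\delta$-weak, so $Q\not\subset\overline V$. Lemma~\ref{l.marked} gives a $(U,V,k)$-marked saddle to which Lemma~\ref{l.nonhyp} applies. Lemma~\ref{l.crowd} then gives $\varphi\in\cG$ with $d_{C^1}(\varphi,\id)\le C\delta$ and $\varphi\circ f\in\cC(U,V,k,a)$. Now let $\delta\to0$.
\end{proof}

\section{The Anosov case}\label{s.anosov}

Near an Anosov diffeomorphism no periodic points can be created. We distinguish periodic orbits by their escape rates instead.

\begin{lemma}\label{l.escape}
Let $p$ be a hyperbolic fixed point of $F\in\cG$, and put $J=|\det DF|_{E^u(p)}|$. Then
$$\log J=\sup_B\ \limsup_{N\to\infty}\ -\frac1N\log\mu\Bigl(\bigcap_{i=0}^NF^{-i}(B)\Bigr),$$
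where $B$ ranges over the neighborhoods of $p$.
\end{lemma}

\begin{proof}
The rate increases as $B$ shrinks. So we may take $B=B^u\times B^s$ to be a product of balls of the same small radius, in a chart and norms adapted to $E^u(p)\oplus E^s(p)$. Put $B_N=\bigcap_{i=0}^NF^{-i}(B)$, and fix $\theta>0$.

By the graph transform, $F^N$ maps each slice $(B^u\times\{s\})\cap B_N$ onto a graph over $B^u$. The slopes of all these graphs tend uniformly to zero with the radius of $B$. For small $B$, the Jacobian of $F$ along them therefore lies between $e^{-\theta}J$ and $e^\theta J$.

Up to constants independent of $N$ and $s$, the measure of each slice thus lies between $(e^\theta J)^{-N}$ and $(e^{-\theta}J)^{-N}$. Fubini's theorem gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.A}(b)]
As before, $gf^ag^{-1}=f^{\eps a}$ with $a\ge1$ and $\eps=\pm1$. By (G4), both $\mu$ and $g_*\mu$ are ergodic for $f^a$, and they have the same mass. Suppose that they are not mutually singular. Then they are equal.

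Let $p$ have period $\pi$, and put $F=f^{a\pi}$. The homeomorphism $g$ preserves $\mu$ and conjugates $F$ near $p$ to $F^\eps$ near $g(p)$. Since $\det DF=1$, the maps $F$ and $F^{-1}$ have the same unstable Jacobian at $g(p)$. Lemma~\ref{l.escape} shows that $\chi$ takes the same value on the orbits of $p$ and $g(p)$. By (G4), $g$ preserves every periodic orbit of $f$.

Choose a saddle $O$, an open set $U$ that isolates it, and a second saddle $Q$. The two saddles have the same index, and $Q\not\subset\overline U$. For each $k$, Lemma~\ref{l.marked} gives a $(U,U,k)$-marked saddle $(x_i)$. Both $x_0$ and $g(x_0)$ lie on this saddle, so both $k$-follow it. Proposition~\ref{p.crit} shows that $g$ is a power of $f$.
\end{proof}

\section{Commuting surjections}\label{s.surj}

A non-injective map may collapse a crowd of periodic points, so we replace counting by entropy. Next to a marked orbit we create a horseshoe with more entropy than any invariant set that avoids this orbit. The preimage of the horseshoe must then also come close to the marked orbit.

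An invariant splitting $E\oplus F$ into non-zero bundles of constant dimension is \emph{$N$-dominated} if $\|Df^nv\|\le\frac12\|Df^nw\|$ for all $n\ge N$ and all unit vectors $v\in E_x$, $w\in F_x$. It is \emph{dominated} if it is $N$-dominated for some $N$. For a linear map $A$, put $\|A\|_\wedge=\max_j\|\Lambda^jA\|$, and let
$$\sigma(f)=\lim_{n\to\infty}\frac1n\log\max_{x\in M}\|Df^n(x)\|_\wedge.$$
We use two results of Buzzi, Crovisier and Fisher.

\begin{theorem}[\cite{BCF}]\label{t.BCF}
\begin{enumerate}
\item[(i)] For generic $f\in\cG$ with no dominated splitting on $M$, the supremum of the topological entropies of the horseshoes of $f$ equals $\sigma(f)$.
\item[(ii)] Given $L,\delta>0$, there are $N,T$ with the following property. Let $f\in\cG$ satisfy $\|Df^{\pm1}\|\le L$, and let $X$ be a saddle of period at least $T$ with no $N$-dominated splitting. For every neighborhood $D$ of $X$ and every $\theta>0$, there is $f'\in\cG$ that is $\delta$-close to $f$, equals $f$ outside $D$, and has a horseshoe in $D$ of entropy greater than $\chi(X)-\theta$.
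\end{enumerate}
\end{theorem}

Let $\cD(U,V,k)$ be the set of $f\in\cG$ for which there are a $(U,V,k)$-marked sequence $\xi$, an open set $D$, a horseshoe $K\subset D$ and an integer $n\ge1$ such that:
\begin{enumerate}
\item[(D1)] every point of $\overline D$ $k$-follows $\xi$;
\item[(D2)] $\frac1n\log\|Df^n(y)\|_\wedge<h_{\rm top}(f|_K)$ whenever $y,f(y),\dots,f^n(y)\notin D$.
\end{enumerate}
This set is open, by compactness and the persistence of horseshoes. It decreases as $k$ increases.

\begin{proposition}\label{p.entropy}
Let $f\in\cR_0$ have no dominated splitting on $M$, and let it satisfy the conclusion of Theorem~\ref{t.BCF}(i). Then $f$ has a saddle $O$ with the following property. If $(U,V)$ is adapted to $O$ and $\overline V\ne M$, then $f$ lies in the closure of $\cD(U,V,k)$ for every $k$.
\end{proposition}

\begin{proof}
Write $\sigma=\sigma(f)$. By Ruelle's inequality and the density of periodic measures, the entropy of a horseshoe is at most the supremum of $\chi$ over its saddles. So there is an index $u$ such that, for every $\theta>0$, some saddle of index $u$ has $\chi>\sigma-\theta$. Let $O$ be any saddle of index $u$.

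Fix a small $\delta>0$. Take $N,T$ from Theorem~\ref{t.BCF}(ii), with $L$ bounding the derivatives of all maps near $f$ and of their inverses. Choose a saddle $Q$ of index $u$ with $\chi(Q)>\sigma-\delta/8$. We may assume that $Q\not\subset\overline V$. Otherwise, replace $Q$ by a saddle that shadows a homoclinic loop of $Q$ through $M\setminus\overline V$, followed by many turns around $Q$.

Since $\cD(U,V,k)$ decreases with $k$, we may increase $k$ freely. Lemma~\ref{l.marked} gives a $(U,V,k)$-marked saddle $X=(x_i)$ with $\chi(X)>\sigma-\delta/8$ and period $q>T+2(\ell+2k+2)$.

For $\ell+k<i<q-k$, let $B_i=e^\delta\id$ on $E^u(x_i)$. Use Lemma~\ref{l.franks} to compose $f$ with a diffeomorphism of arbitrarily small support that fixes these $x_i$ with derivative $\widehat B_i$. The resulting map $f_1$ still has $X$ as a saddle. We have changed the derivative at more than half of its points, so
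$$\chi_{f_1}(X)>\sigma+3\delta/8.$$

\noindent\emph{Claim. If $k$ is large, then $X$ has no $N$-dominated splitting for $f_1$.}

Otherwise, take a sequence $k\to\infty$ along which such splittings exist and have fixed dimensions. Every $w\in M$ is a limit of points of the sets $\{x_0,\dots,x_\ell\}$. The derivative is unchanged for $k-1$ iterates before and after these points. Passing to a subsequence, we obtain an $N$-dominated splitting for $f$ along the orbit of $w$. Along a given orbit, a dominated splitting with given dimensions is unique. So these splittings form a dominated splitting on $M$, a contradiction.

\medskip
Choose an open neighborhood $D$ of $X$ that satisfies (D1) for $f$, with $\xi=(x_i)$. Take the support of the first perturbation very close to $X$, and apply Theorem~\ref{t.BCF}(ii) to $f_1$ in a very small neighborhood of $X$. We obtain a map $f_2$ that equals $f$ outside a compact subset of $D$ and has a horseshoe in $D$ of entropy greater than $\sigma+\delta/4$. It is as $C^0$-close to $f$ as we wish, so it satisfies (D1).

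Orbit segments of $f_2$ that avoid $D$ are orbit segments of $f$, with the same derivatives. By the definition of $\sigma$, (D2) holds for $n$ large. Thus $f_2\in\cD(U,V,k)$. As $\delta\to0$, the maps $f_2$ converge to $f$ in $\cG$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.B}]
Let $f$ be as in Proposition~\ref{p.entropy}. By genericity, we may assume that $f$ is on the boundary of none of the open sets $\cD(U,V,k)$ with $U,V\in\cB$. Let $O$ be the saddle given by the proposition, and let $\pi$ be its period. Choose $U,V\in\cB$ adapted to $O$, with $\Fix(f^\pi)\subset V$ and $\overline V\ne M$. Then $f\in\cD(U,V,k)$ for every $k$. Let $\xi,D,K,n$ be the corresponding data.

Let $g$ be a continuous surjection that commutes with $f$. The compact invariant set $\widetilde K=g^{-1}(K)$ has $K$ as a factor, so
$$h_{\rm top}(f|_{\widetilde K})\ge h_{\rm top}(f|_K).$$
If $\widetilde K$ missed $D$, then the variational principle, Ruelle's inequality and (D2) would give
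$$h_{\rm top}(f|_{\widetilde K})\le\max_{y\in\widetilde K}\frac1n\log\|Df^n(y)\|_\wedge<h_{\rm top}(f|_K).$$
Hence there is $y\in D$ with $g(y)\in K\subset D$. By (D1), both $y$ and $g(y)$ $k$-follow $\xi$. Since $g(O)\subset\Fix(f^\pi)\subset V$, Proposition~\ref{p.crit} applies with $a=1$.
\end{proof}

\appendix
\section{Conservative perturbations}\label{s.app}

We use a finite atlas of Moser or Darboux charts, in which the preserved form is standard. In the symplectic case we take a Riemannian metric of the form $\omega(\cdot,J\cdot)$, with $J$ an almost complex structure.

The first lemma is the standard conservative form of Franks' lemma \cite{Fr}, together with its analogue for translations.

\begin{lemma}\label{l.franks}
For $\theta$ and $\rho$ sufficiently small and for any $x\in M$, the following hold.
\begin{enumerate}
\item[(i)] Let $L$ be a conservative map of $T_xM$ with $\|L-\id\|\le\theta$. Then some $\varphi\in\cG$ satisfies $\varphi(x)=x$ and $D\varphi(x)=L$.
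\item[(ii)] Let $\dist(x,x')\le\theta\rho$. Then some $\varphi\in\cG$ satisfies $\varphi(x')=x$.
\end{enumerate}
In both cases $\varphi$ is supported in $B(x,\rho)$ and $d_{C^1}(\varphi,\id)\le C\theta$.
\end{lemma}

\begin{proof}
Work in a chart centered at $x$, rescaled to unit size. In (i), take the linear vector field $Y=\log L$. In (ii), take the constant vector field $Y=x-x'$. In the symplectic case $Y$ has a polynomial Hamiltonian, and in the volume case $\iota_Y\mu$ has a polynomial primitive. Their coefficients are $O(\theta)$.

Multiply the Hamiltonian or the primitive by a fixed bump function equal to $1$ near the origin, and take the time-one map of the resulting vector field. Scaling back does not increase its $C^1$ distance to the identity.
\end{proof}

\begin{lemma}\label{l.linear}
\begin{enumerate}
\item[(i)] Let $E\subset T_xM$ be a proper non-zero subspace, Lagrangian in the symplectic case. Every $B\in GL(E)$ close to the identity extends to a conservative map $\widehat B$ with $\|\widehat B-\id\|\le C\|B-\id\|$. If $B=e^t\id$ with $t>0$, then $\widehat B$ acts on $T_xM/E$ as a scalar in $(0,1)$.
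\item[(ii)] Let $A$ be a conservative matrix with an eigenvalue of modulus one. Then $A$ is a limit of conservative matrices that have eigenvalues of modulus one, all of which are roots of unity.
\item[(iii)] Let $A$ be a conservative matrix whose spectrum meets the unit circle exactly in $\{1\}$. Then $A$ is the limit, as $t\downarrow0$, of hyperbolic conservative matrices that have the eigenvalue $e^t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) In the volume case, let $\widehat B$ act on $E^\perp$ as the scalar $(\det B)^{-1/(d-\dim E)}$. In the symplectic case, $E^\perp=JE$ is Lagrangian and $\omega$ identifies it with $E^*$. Let $\widehat B$ act on it as the inverse transpose of $B$.

(ii) Let $e^{\pm i\alpha}$ be a pair of non-real eigenvalues. In the complexification, let $S_t$ act by $e^{\pm it}$ on their generalized eigenspaces, and by the identity on the other generalized eigenspaces. Then $S_t$ is real, has determinant one, and commutes with $A$. In the symplectic case it preserves $\omega$, because the generalized eigenspaces of $\lambda$ and $\lambda'$ are $\omega$-orthogonal unless $\lambda\lambda'=1$. Replace $A$ by $S_tA$, with $t$ small and $e^{i(\alpha+t)}$ a root of unity. Do this for each such pair.

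(iii) In the volume case, let $E$ be a line fixed pointwise by $A$. In the symplectic case, the generalized eigenspace of $1$ is a symplectic subspace on which $A$ is unipotent. It contains an invariant subspace $E_0$ that is Lagrangian in it: choose a fixed vector $v$, pass to $v^\omega/\RR v$, and argue by induction. Let $E$ be the sum of $E_0$ and the unstable space of $A$. This is an invariant Lagrangian subspace.

In both cases, take $B=e^t\id$ on $E$. Passing from $A$ to $\widehat BA$ multiplies the eigenvalues on $E$ by $e^t$, and those on the quotient by a scalar slightly less than $1$. For small $t>0$, the matrix $\widehat BA$ is therefore hyperbolic and has the eigenvalue $e^t$.
\end{proof}

\begin{lemma}\label{l.create}
Let $x$ be a periodic point of $f\in\cG$ of minimal period $q$, and let $A=Df^q(x)$, read in a chart centered at $x$. Suppose that a vector $v\ne0$ has minimal period $m$ under $A$.

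Then for each $N$ there is $f'\in\cG$, arbitrarily $C^1$-close to $f$ and equal to $f$ outside an arbitrarily small neighborhood of the orbit of $x$, with $N$ distinct orbits of minimal period $mq$. Each of them contains a point arbitrarily close to $x$ at which $Df'^{mq}$ is arbitrarily close to $A^m$.
\end{lemma}

\begin{proof}
The vectors $lA^iv$, for $1\le l\le N$ and $0\le i<m$, are non-zero and distinct. Indeed, an equality $lA^iv=l'A^{i'}v$ forces $l=l'$ by periodicity, and then $i=i'$. Choose $c>0$ less than a third of their norms and of their mutual distances.

Put $F=f^q$ and $y_l=\rho lv$. As $\rho\to0$,
$$F^i(y_l)=\rho lA^iv+o(\rho)\qquad(0\le i\le m).$$
In particular $F^m(y_l)-y_l=o(\rho)$. The balls $B(y_l,c\rho)$ are disjoint, and they contain none of the points $F^i(y_{l'})$ with $0<i<m$.

By Lemma~\ref{l.franks}(ii), there is $\varphi\in\cG$ supported in these balls that sends each $F^m(y_l)$ to $y_l$, and $\varphi\to\id$ in the $C^1$ topology as $\rho\to0$. For $f'=\varphi\circ f$, the points $y_l$ lie on distinct orbits of minimal period $mq$, and $Df'^{mq}(y_l)\to A^m$.
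\end{proof}

\end{document}
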